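\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathsf m}
\newcommand{\Op}{O_\prec}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks
\begin{document}

\begin{center}\large\bf
Free energy fluctuations of the Sherrington--Kirkpatrick model\\ with infinitely many spin components
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Sherrington--Kirkpatrick model with $N$ vector spins and Gaussian disorder, in the limit of infinitely many spin components. We determine the fluctuation of the extensive free energy at every fixed temperature. Below the critical temperature it is Gaussian of order $N^{1/5}$, with an explicit variance. This proves the exponent conjectured by Aspelmeier and Braun. The result includes zero temperature, where it is a central limit theorem for the value of the Max-Cut semidefinite program with a GOE cost matrix. At the critical temperature the fluctuation is Gaussian of order $\sqrt{\log N}$, with a constant different from that of the Ising and spherical models. Above it the fluctuation is Gaussian of order one. We also find the leading finite-size correction in the low temperature phase.
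\end{abstract}

\tableofcontents

\section{Introduction}

In the $m$-component Sherrington--Kirkpatrick (SK) model, each site $i\le N$ carries a spin $\sigma_i\in\R^m$ with $|\sigma_i|^2=m$, and the spins interact through a GOE matrix $W$. We normalize the free energy at temperature $T$ as
\begin{equation}\label{eq:FNm}
F_{N,m}=\frac{2T}{m}\log\int\exp\Big(\frac1{2T}\sum_{i,j}W_{ij}\,\sigma_i\cdot\sigma_j\Big)d\omega(\sigma),
\end{equation}
where $\omega$ is the product of the uniform probability measures. The infinite-component model has the free energy $F_N=\lim_{m\to\infty}F_{N,m}$.

To leading order this model agrees with the spherical SK model \cite{AJKT}, which has one global constraint in place of $N$ local ones. Both have critical temperature $T=1$. The fluctuation of the spherical model was found by Baik and Lee \cite{BL}. For $T>1$ it comes from a linear statistic of all the eigenvalues and is Gaussian of order one. For $T<1$ it comes from the top eigenvalue and is Tracy--Widom of order $N^{1/3}$.

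For the infinite-component model with $T<1$, Aspelmeier and Braun \cite{AB} argued by replica methods that the fluctuation has order $N^\mu$ with $\frac15\le\mu<\frac3{10}$, and they conjectured that $\mu=\frac15$. The Gaussian Poincar\'e inequality gives only $\Var F_N\le 2N$. To our knowledge, neither the exponent nor the limiting law has been established.

We approach this problem with the strategy that Lee and Li \cite{LL}, following \cite{BL}, used for the spherical model whose disorder is a Wigner matrix plus an independent diagonal matrix. They replace the partition function by its value at a real saddle point, show that at low temperature the saddle point sticks to the spectral edge, and read off the fluctuation from the spectrum. In our model there are $N$ Lagrange multipliers. The saddle point is therefore itself a diagonal matrix $D$, and the relevant deformed Wigner matrix $W-D$ has a deformation that depends on $W$.

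\subsection{Main contribution}

We prove that $F_N$ is asymptotically Gaussian at every fixed temperature, and that
\begin{itemize}
\item if $0\le T<1$, then $\Var F_N\sim\sigma_T^2N^{2/5}$ with an explicit $\sigma_T>0$;
\item if $T=1$, then $\Var F_N\sim\frac12\log N$;
\item if $T>1$, then $\Var F_N\to-2T^2\log(1-T^{-2})$.
\end{itemize}
The low temperature phase lies between the two mechanisms of \cite{BL,LL}. Its fluctuation is a linear statistic, but one that involves only about $N^{2/5}$ eigenvalues at the edge.

\subsection{Related works}

\subsubsection{Fluctuations in the spherical and Ising models}

The critical spherical model was treated in \cite{Landon,JKOP}, and the critical Ising model by Du and Huang \cite{DH}; see \cite{CLSX} for the critical window. In both models $\log Z$ is asymptotically Gaussian with variance $\frac16\log N$. The corresponding quantity here is $F_N/2$, and its variance is asymptotic to $\frac18\log N$. For the Ising model at low temperature, polynomial variance bounds were proved in \cite{AL}, and the preprints \cite{OAI} give the exponent $\frac16$ and the existence of a limiting law. These works concern scalar spins.

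\subsubsection{Spins with many components}

The limit $m\to\infty$ goes back to de Almeida, Jones, Kosterlitz and Thouless \cite{AJKT}. Hastings \cite{Hastings} observed that constant Lagrange multipliers are a poor approximation at low temperature. He predicted that the spins condense into about $N^{2/5}$ modes, a scale which balances the spread of the top eigenvalues against the cost of the local constraints. The picture was developed and tested numerically in \cite{AM,LDY}. These works are not rigorous, but they suggest the scales that appear in our proof.

\subsection{Relation to semidefinite programming}

At $T=0$ the free energy equals
\[
\mathrm{SDP}(W)=\max\{\tr WX:\ X\succeq0,\ X_{11}=\dots=X_{NN}=1\}.
\]
This is the Goemans--Williamson relaxation \cite{GW} of the ground state problem for the Ising SK model. Montanari and Sen \cite{MS} proved that $\mathrm{SDP}(W)=2N+o(N)$. With $\alpha_0=(15\pi/4)^{2/5}$, Theorem \ref{thm:low} gives
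\[
\E\,\mathrm{SDP}(W)=2N-\tfrac57\alpha_0N^{3/5}+O(N^{1/2+\epsilon}),\qquad
\frac{\mathrm{SDP}(W)-\E\,\mathrm{SDP}(W)}{N^{1/5}}\Rightarrow\mathcal N\Big(0,\frac{4\alpha_0^4}{9\pi^2}\Big).
\]

\subsection{Organization of the paper}

Section \ref{sec:model} states the results, and Section \ref{sec:pre} collects the tools. Section \ref{sec:def} studies a diagonal matrix built from the top eigenvectors. Sections \ref{sec:exp} and \ref{sec:poi} prove an expansion of the free energy and a Poincar\'e inequality at the spectral edge. The main theorems are deduced in Sections \ref{sec:low} and \ref{sec:high}. Three auxiliary lemmas are proved in the appendix.

\section{Model and main results}\label{sec:model}

\subsection{Definition of the model}

Throughout, $W$ is symmetric, and its entries $W_{ij}$, $i\le j$, are independent centered Gaussians of variance $(1+\delta_{ij})/N$. We write $W=U\Lambda U^\top$, where $\Lambda=\diag(\lambda)$, $\lambda_1\ge\dots\ge\lambda_N$, and $U=(u_1,\dots,u_N)$ is a Haar orthogonal matrix independent of $\lambda$. We put $\langle A,B\rangle=\tr A^\top B$. The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$. The Euclidean norm of a vector is $|x|$, and $|x|_I$ is the norm of its restriction to an index set $I$.

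\begin{definition}
For $T\ge0$, set
\begin{equation}\label{eq:F}
F_N=F(W)=\max\{\langle W,X\rangle+T\log\det X:\ X\succeq0,\ X_{ii}=1\text{ for all }i\}.
\end{equation}
When $T=0$, every term of the form $T\log(\cdot)$ is read as zero, and $F_{N,m}=m^{-1}\max_\sigma\sum W_{ij}\sigma_i\cdot\sigma_j$.
\end{definition}

The next lemma, proved in the appendix, identifies \eqref{eq:F} with the limit of \eqref{eq:FNm}. It plays the role of the crude bound on the contour integral in \cite{BL,LL}.

\begin{lemma}\label{lem:m}
For all $N,m\ge1$ and $T\ge0$, we have $|F_{N,m}-F_N|\le2N\|W\|/m$.
\end{lemma}

\subsection{Main results}

For $0\le T<1$, define
\[
f_T=2-\tfrac32T+T\log T,\qquad
\alpha_T=\Big(\frac{15\pi(1-T)}{4-2T}\Big)^{2/5},\qquad
\sigma_T=\frac{(2-T)\alpha_T^2}{3\pi}.
\]

\begin{theorem}[Low temperature]\label{thm:low}
Fix $0\le T<1$. For every $\epsilon>0$,
\[
\E F_N=Nf_T-\tfrac57(1-T)\alpha_TN^{3/5}+O(N^{1/2+\epsilon}).
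\]
Moreover, $N^{-2/5}\Var F_N\to\sigma_T^2$ and $N^{-1/5}(F_N-\E F_N)\Rightarrow\mathcal N(0,\sigma_T^2)$.
\end{theorem}

\begin{theorem}[Critical temperature]\label{thm:crit}
If $T=1$, then $\Var F_N\sim\frac12\log N$ and $(\frac12\log N)^{-1/2}(F_N-\E F_N)\Rightarrow\mathcal N(0,1)$.
\end{theorem}

\begin{theorem}[High temperature]\label{thm:high}
Fix $T>1$ and let $v_T=-2T^2\log(1-T^{-2})$. Then $\Var F_N\to v_T$ and $F_N-\E F_N\Rightarrow\mathcal N(0,v_T)$.
\end{theorem}

Since $\E\|W\|^2$ is bounded, Lemma \ref{lem:m} transfers these results to finite $m$.

\begin{corollary}
The variance asymptotics and the central limit theorems hold for $F_{N,m}$ with $m=m(N)$, provided that $m/N^{4/5}\to\infty$ if $T<1$, that $m\ge N$ if $T=1$, and that $m/N\to\infty$ if $T>1$.
\end{corollary}

\subsection{Outline of the proof}

Let $\rho_{sc}$ be the semicircle density, and define $\gamma_a$ by $\int_{\gamma_a}^2\rho_{sc}=a/N$. By the rigidity theorem of \cite{EYY}, there is a sequence $1\le\varphi_N=N^{o(1)}$ such that
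\begin{equation}\label{eq:rigid}
|\lambda_a-\gamma_a|\le\varphi_NN^{-2/3}\min(a,N+1-a)^{-1/3}\qquad(1\le a\le N)
\end{equation}
with high probability. Here and below, this means with probability $1-O(N^{-r})$ for every $r$. We call $\lambda$ \emph{rigid} if \eqref{eq:rigid} holds. We write $\xi\prec\zeta$, or $\xi=\Op(\zeta)$, if $|\xi|\le N^\epsilon\zeta$ with high probability for every $\epsilon>0$. When a rigid $\lambda$ is fixed, probabilities refer to $U$, and all bounds are uniform in $\lambda$. Set
\[
K=\lceil N^{2/5}\log N\rceil,\qquad L=\lceil N^{7/10}\rceil,\qquad\kappa_k=(k/N)^{2/3}.
\]
For $T<1$, also set
\[
q=1-T,\qquad t=1-T/2,\qquad\delta=\alpha_TN^{-2/5},\qquad p^*_a=(\lambda_a-2+\delta)_+.
\]

The first ingredient is an expansion that is stable under perturbations of the top eigenvalues.

\begin{theorem}[Expansion of the free energy]\label{thm:exp}
Fix $T<1$ and a rigid $\lambda$. Uniformly over deterministic $h\in\R^N$ supported on $[1,K]$ with $|h|\le N^{-1/4}$,
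\[
F(U\diag(\lambda+h)U^\top)\le Nf_T-qN\delta+\tfrac12tN|p^*+h|^2+\Op(N^{1/2}).
\]
For $h=0$ the reverse inequality also holds, with an error of the same order.
\end{theorem}

The error $N^{1/2}$ is far larger than the fluctuation $N^{1/5}$. We therefore use the expansion only to find derivatives. By convexity, it determines the gradient of $\lambda\mapsto\E_UF$ to leading order. The second ingredient turns this into a statement about fluctuations. For an integer $k$, put $k_j=\min(2^jk,N)$, $I_0=[1,k]$ and $I_j=(k_{j-1},k_j]$. We call the $I_j$ the \emph{dyadic blocks starting at $k$}.

\begin{theorem}[Poincar\'e inequality at the edge]\label{thm:poi}
Let $N^{1/5}\le k\le N$. Let $\Phi(\lambda)$ be locally Lipschitz, with $|\Phi|+|\nabla\Phi|$ bounded by a fixed power of $N+|\lambda|$. Then, with an absolute constant $C$,
\[
\Var\Phi\le C\,\E\Big[\mathbf 1_{\{\lambda\text{ rigid}\}}\Big(N^{-2/3}\sum_jk_j^{1/6}|\nabla\Phi|_{I_j}\Big)^2\Big]+O(N^{-1}).
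\]
\end{theorem}

On the top $N^{2/5}$ eigenvalues this gains a factor $N^{-1/5}$ over the usual Poincar\'e inequality, which is exactly the gain required. Finally, the optimizer $X$ in \eqref{eq:F} almost commutes with $W$, and this makes the fluctuation due to $U$ negligible. The critical case follows the same plan, with $N^{1/4}$ eigenvalues in place of $N^{2/5}$.

\subsection{Remarks}

The proof uses the orthogonal invariance of $W$ and does not cover other Wigner matrices. We do not treat temperatures that depend on $N$, nor fixed $m$. We have no reason to think that the conditions on $m$ in the corollary are optimal.

\section{Preliminaries}\label{sec:pre}

Constants $c,C>0$ may depend on $T$. Whenever we take expectations, the variables involved have all moments bounded by powers of $N$. Complements of high probability events then contribute negligibly, and we discard them without comment.

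\subsection{Consequences of rigidity}

For rigid $\lambda$, the eigenvalue counting function is uniformly within $N^{o(1)}$ of its semicircle counterpart. Integration by parts gives
\begin{equation}\label{eq:TV}
\Big|\sum_a\phi(\lambda_a)-N\int\phi\rho_{sc}\Big|\le N^{o(1)}\int_{-3}^{2+\varphi_NN^{-2/3}}|\phi'|.
\end{equation}
For $a\ge N^{1/5}$ we have $2-\lambda_a\asymp\kappa_a$ and $\lambda_1-\lambda_a\le C\kappa_a$. Define
\[
\Pi_k=\sum_{a>k}u_au_a^\top,\qquad G_k=\sum_{a>k}\frac{u_au_a^\top}{2-\lambda_a}.
\]
Recall that $\int(2-x)^{-1}\rho_{sc}=1$ and $\int\log(2-x)\rho_{sc}=\frac12$. Hence, for $K\le k\le N/2$,
\begin{equation}\label{eq:Gk}
\tr G_k=N(1+O(\kappa_k^{1/2})),\qquad\|G_k\|_F^2\le CN\kappa_k^{-1/2},\qquad\sum_{a>k}\log(2-\lambda_a)=\frac N2+O(k\log N).
\end{equation}
For $T<1$, the vector $p^*$ is supported on $[1,K]$ and its entries are at most $2\delta$. Since $\rho_{sc}(2-x)=\pi^{-1}\sqrt x\,(1+O(x))$, the sums $\sum p_a^*$ and $|p^*|^2$ equal $\frac4{15\pi}N\delta^{5/2}$ and $\frac{16}{105\pi}N\delta^{7/2}$, up to relative errors $O(N^{-1/3})$. By the choice of $\alpha_T$,
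\begin{equation}\label{eq:p}
t\sum_ap^*_a=q\,(1+O(N^{-1/3})),\qquad t|p^*|^2=\tfrac47q\delta\,(1+O(N^{-1/3})).
\end{equation}

\subsection{Central limit theorems for linear statistics}

The following is the GOE case of \cite[Theorem 2.11]{LSX}.

\begin{lemma}\label{lem:LSX}
Let $g\in C_c^2(\R)$ and $N^{-2/3+c}\le\delta\le N^{-c}$. After a deterministic centering, $\sum_ag((\lambda_a-2)/\delta)$ converges in law to a Gaussian with variance
\[
\mathcal V(g)=\frac1{4\pi^2}\int_\R|\xi|\,\Big|\int_\R g(-x^2)e^{-i\xi x}dx\Big|^2d\xi.
\]
\end{lemma}

For $z>2$, let $\mm(z)=\int(z-x)^{-1}\rho_{sc}=\frac12(z-\sqrt{z^2-4})$. Fix a smooth cutoff $\chi$ that equals $1$ for $x\le2+\frac12N^{-1/2}$, vanishes for $x\ge2+\frac34N^{-1/2}$, and has $|\chi'|\le C\sqrt N$. Put
\[
\ell_z=\sum_a\chi(\lambda_a)\log(z-\lambda_a).
\]
For rigid $\lambda$ and $z\ge2+N^{-1/2}$, this is $\log\det(z-W)$. Results of the next type are well known. The appendix gives a short proof, by Johansson's method \cite{Joh}, for the range that we need.

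\begin{lemma}\label{lem:logdet}
Let $2+N^{-1/2}\le z=z_N\le C$ and $v=-2\log(1-\mm(z)^2)$. Then all moments of $(\ell_z-\E\ell_z)/\sqrt v$ converge to those of $\mathcal N(0,1)$.
\end{lemma}

\subsection{Quadratic forms on the sphere}

Let $w$ be uniform on the unit sphere of a subspace of dimension $n\ge N/2$, with orthogonal projection $\Pi$. For a deterministic symmetric $M$ and $1\le r\le N/32$,
\begin{equation}\label{eq:HW}
\mathbb P\Big(\Big|w^\top Mw-\frac{\tr\Pi M}n\Big|>\frac CN\big(\sqrt r\|M\|_F+r\|M\|\big)\Big)\le4e^{-r}.
\end{equation}
To see this, write $w$ as a normalized Gaussian vector and apply the Hanson--Wright inequality to the traceless part of $\Pi M\Pi$ on the subspace. In particular, the deviation is $\Op(\|M\|_F/N)$, and its $L^4$ norm is $O(\|M\|_F/N)$. Also $w\cdot x\prec|x|/\sqrt N$ for deterministic $x$.

We also need a uniform lower bound, of a kind familiar from low-rank matrix recovery \cite{KRT}. It is proved in the appendix.

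\begin{lemma}\label{lem:small}
Let $K\le l\le N/100$, and let $w_i\in\R^l$ be the rows of $(u_1,\dots,u_l)$. Simultaneously for all $Q\succeq0$ with $\tr Q\le1$,
\[
\|Q\|_F\le\frac CN\sum_i|Nw_i^\top Qw_i-\tr Q|+\Op(\sqrt{l/N}).
\]
\end{lemma}

\subsection{The saddle point}

In this subsection $W$ is any symmetric matrix. For a diagonal $D$, write $S=D-W$ and define
\[
J_D(X')=\tr D-\langle S,X'\rangle+T\log\det X',\qquad R(D)=\tr D-T\log\det(S/T)-NT.
\]
The first is defined for $X'\succeq0$ and the second for positive definite $S$. If $X'$ has unit diagonal, then $J_D(X')$ is the objective in \eqref{eq:F}. Since $x-1-\log x\ge(\sqrt x-1)^2$,
\begin{equation}\label{eq:gap}
R(D)-J_D(X')=\mathcal B(S^{1/2}X'S^{1/2}),\qquad
\mathcal B(M):=\tr\big[M-T-T\log(M/T)\big]\ge\|M^{1/2}-\sqrt T\|_F^2.
\end{equation}
In particular $F(W)\le R(D)$. From now on, $X$ denotes an optimizer of \eqref{eq:F}. The identity matrix is strictly feasible, so convex duality gives a diagonal matrix $D^*\succeq W$ with
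\begin{equation}\label{eq:KKT}
(D^*-W)X=T\cdot I.
\end{equation}
For $T>0$ we have $F(W)=R(D^*)$.

\begin{lemma}\label{lem:dual}
\begin{enumerate}
\item Let $X'\succeq0$ have diagonal entries in $[\frac12,2]$. Put $d_i=X'_{ii}-1$ and $d'_i=(SX')_{ii}-T$. Then
\[
F(W)\ge J_D(X')-2|d||d'|-2(\|S\|+T)|d|^2.
\]
\item If $S$ is positive definite, then $\|D-D^*\|_F^2\le2(\|S\|+T)(R(D)-F(W))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=I+\diag(y)$ with all $y_i\ge-\frac12$. We have $\log(1+y_i)\ge y_i-y_i^2$, so
\[
J_D(YX'Y)\ge J_D(X')-2y\cdot d'-\big(\|S\|\max_iX'_{ii}+2T\big)|y|^2.
\]
For the first claim, take $y_i=(X'_{ii})^{-1/2}-1$. Then $YX'Y$ has unit diagonal and $|y_i|\le|d_i|$.

For the second claim, take $X'=X$. By \eqref{eq:KKT}, $d'_i=D_{ii}-D^*_{ii}\le S_{ii}\le\|S\|$. We may therefore choose $y=-d'/(2\|S\|+2T)$. The claim follows from $J_D(YXY)\le R(D)$.
\end{proof}

\subsection{Averaging over the eigenvectors}

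For $\lambda\in\R^N$, let $\bar F(\lambda)=\E_UF(U\diag(\lambda)U^\top)$. This function is convex, Lipschitz, symmetric and nondecreasing. It increases by $Nc$ when $c$ is added to every coordinate. Hence, for almost every ordered $\lambda$, the gradient $\bar x=\nabla\bar F(\lambda)$ exists and satisfies
\begin{equation}\label{eq:mono}
\bar x_1\ge\dots\ge\bar x_N\ge0,\qquad\sum_a\bar x_a=N,\qquad\bar x_a\le N/a.
\end{equation}
The ordering follows from the subgradient inequality between $\lambda$ and its transpositions. Since $X$ is a subgradient of $F$, we also have $\bar x_a=\E_U\,u_a^\top Xu_a$. For any $\Psi=\Psi(\lambda)$,
\begin{equation}\label{eq:split}
\Var(F_N-\Psi)=\E\Var_UF_N+\Var(\bar F-\Psi).
\end{equation}

\begin{lemma}\label{lem:U}
We have $\Var_UF_N\le CN^{-1}\E_U\|WX-XW\|_F^2$. If $D=cI+\Delta$ with $c\in\R$ and $\Delta$ diagonal, then
\[
\|WX-XW\|_F^2\le8\|\Delta\|^2\|X\|_F^2+8\|X\|\,\|D-D^*\|_F^2.
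\]
\end{lemma}

\begin{proof}
Changing the sign of a column of $U$ does not change $W$, so we may take $U\in SO(N)$. This group has Poincar\'e constant $O(1/N)$ in the Frobenius metric \cite{Meckes}. Wherever the Lipschitz function $U\mapsto F_N$ is differentiable, its derivative along $e^{r\Omega}U$, with $\Omega$ antisymmetric, is $\tr\Omega(WX-XW)$. This proves the first bound.

By \eqref{eq:KKT}, $WX-XW=D^*X-XD^*$. For a diagonal matrix $\xi$ we have $\|\xi X\|_F^2=\sum\xi_{ii}^2(X^2)_{ii}\le\|X\|\|\xi\|_F^2$. Taking $\xi=D-D^*$ gives the second bound.
\end{proof}

\section{The diagonal deformation generated by the top eigenvectors}\label{sec:def}

Fix a rigid $\lambda$ and a deterministic $p\in\R^N$ supported on $[1,K]$. Put $P=\diag(p)$ and $\rho=|p|$. Define a traceless diagonal matrix $\Delta$ and an error matrix $E$ by
\begin{equation}\label{eq:Delta}
\Delta_{ii}=\tfrac12\big(N(UPU^\top)_{ii}-\tr P\big),\qquad E=U^\top\Delta U-P.
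\end{equation}
The point of this choice is that $\Delta$ acts like $P$ on the top eigenvectors. We write $M_{[l]}$ for the upper left $l\times l$ block of $M$. All estimates below are uniform in $p$.

\begin{lemma}\label{lem:top}
We have $\|\Delta\|\prec\rho$ and $\tr\Delta^2=\frac12N\rho^2(1+\Op(N^{-1/10}))$. For $K\le l\le N$,
\begin{equation}\label{eq:top}
\|E_{[l]}\|\prec\rho\sqrt{l/N},\qquad\big\|(U^\top\Delta^2U-\tfrac12\rho^2-2P^2)_{[l]}\big\|\prec\rho^2\sqrt{l/N}.
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\|\Delta\|$ follows from \eqref{eq:HW}, and it implies \eqref{eq:top} for $l>N/100$.

For smaller $l$, let $Z$ be an $N\times l$ standard Gaussian matrix with rows $z_i$, and let $\Sigma=Z^\top Z/N$. We realize $(u_1,\dots,u_l)$ as $N^{-1/2}Z\Sigma^{-1/2}$. This matrix is independent of $\Sigma$; call its rows $w_i$. With high probability, $\|\Sigma^{\pm1/2}-I\|\le C\sqrt{l/N}$.

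Regard $P$ as an $l\times l$ matrix, and set $\tilde\Delta_i=\frac12(z_i^\top Pz_i-\tr P)$. Applying \eqref{eq:HW} conditionally on $\Sigma$ gives
\[
2(\Delta_{ii}-\tilde\Delta_i)=Nw_i^\top(P-\Sigma^{1/2}P\Sigma^{1/2})w_i=\sum_ap_a(1-\Sigma_{aa})+\Op(\rho\sqrt{l/N})\prec\rho\sqrt{l/N}.
\]
Hence, for $r=1,2$, the block $(U^\top\Delta^rU)_{[l]}$ is within $\Op(\rho^r\sqrt{l/N})$ of $N^{-1}\sum_i\tilde\Delta_i^rz_iz_i^\top$.

The matrices $\tilde\Delta_i^rz_iz_i^\top$ are independent. Their norms are $\Op(\rho^rl)$, and their second moments have norm $O(\rho^{2r}l)$. Their means are $P$ for $r=1$ and $\frac12\rho^2+2P^2$ for $r=2$. The matrix Bernstein inequality \cite{Tropp}, applied after truncation at norm $N^\epsilon\rho^rl$, proves \eqref{eq:top}.

Finally, $\tr\Delta^2=\frac N2\tr P(P+E)$, and $|\tr PE|\le\sqrt K\rho\|E_{[K]}\|\prec\rho^2N^{-1/10}$.
\end{proof}

Put $\|x\|_\kappa^2=\sum_{a>K}\kappa_ax_a^2$. With the dyadic blocks starting at $K$, we have
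\[
|x^\top Ex|\le2|x|\sum_j\|E_{[k_j]}\|\,|x|_{I_j}.
\]
Since $\sqrt{l/N}=\kappa_l^{3/4}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:form}
|x^\top Ex|\prec\rho\big(\kappa_K^{3/4}|x|^2+\kappa_l^{1/4}|x|\,\|x\|_\kappa\big),
\end{equation}
simultaneously for all $l\ge K$ and all $x$ supported on $[1,l]$. Applying this to $x$ supported on $(k,N]$, we get
\begin{equation}\label{eq:GDG}
\|G_k^{1/2}\Delta G_k^{1/2}\|\prec\rho\,\kappa_k^{-1/2}\qquad(K\le k<N).
\end{equation}

\begin{lemma}\label{lem:bulk}
Let $K\le k\le L$ and $g_k=\tr G_k/(N-k)=1+O(N^{-1/10})$. If $x,y$ are functions of $u_1,\dots,u_k$, then
\begin{equation}\label{eq:iso}
x^\top(G_k-g_k\Pi_k)y\prec N^{-1/2}\kappa_k^{-1/4}|x||y|.
\end{equation}
Moreover,
\begin{gather}
(G_k\Delta G_k)_{ii}=\Delta_{ii}+\Op(\rho N^{-1/10}),\label{eq:resp}\\
\tr G_k\Delta\prec\rho N^{3/5},\qquad\tr(G_k\Delta)^2=\tfrac12N\rho^2(1+\Op(N^{-1/10})),\label{eq:traces}\\
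\|(U^\top\Delta G_L\Delta U)_{[L]}\|\le(\tfrac12\rho^2+2\|P\|^2)(1+\Op(N^{-1/10})).\label{eq:second}
\end{gather}
\end{lemma}

\begin{proof}
Condition on $u_1,\dots,u_k$. This fixes $\Delta$, and the law of $G_k$ is invariant under rotations of the range of $\Pi_k$. So \eqref{eq:iso} follows from \eqref{eq:HW}, \eqref{eq:Gk} and polarization.

For \eqref{eq:resp}, let $x=\Pi_ke_i$. Since $|e_i-x|^2=1-x_i\prec k/N$, we have $x^\top\Delta x=\Delta_{ii}+\Op(\rho k/N)$. Write $G_ke_i=bx+w$ with $w\perp x$. Then $b=1+\Op(N^{-1/10})$ by \eqref{eq:iso}, and $|w|^2\le(G_k^2)_{ii}\prec\kappa_k^{-1/2}$ by \eqref{eq:HW}.

Given $b$ and $|w|$, the direction of $w$ is uniform in a subspace of codimension $k+1$. As $\tr\Delta=0$, the trace of $\Delta$ on this subspace is at most $(k+1)\|\Delta\|$ in absolute value. Therefore
\[
x^\top\Delta w\prec\rho\kappa_k^{-1/4}N^{-1/2},\qquad w^\top\Delta w\prec\rho\kappa_k^{-1/2}(k/N+N^{-1/2})\prec\rho N^{-1/5}.
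\]
This proves \eqref{eq:resp}. Together with Lemma \ref{lem:top}, it gives the second estimate in \eqref{eq:traces}. For the first, note that $\tr G_k\Delta=\sum_i\Delta_{ii}((G_k)_{ii}-N^{-1}\tr G_k)\prec\rho\|G_k\|_F$.

For \eqref{eq:second}, take a $\frac14$-net of size at most $9^L$ in the unit sphere of the span of $\Delta u_1,\dots,\Delta u_L$. Apply \eqref{eq:HW} with $r=3L$. With high probability, the compression of $G_L-g_L\Pi_L$ to this span has norm at most
\[
C(\sqrt L\|G_L\|_F+L\|G_L\|)/N\le CN^{-1/10}.
\]
Now use the second estimate in \eqref{eq:top}.
\end{proof}

\section{Expansion of the free energy: proof of Theorem \ref{thm:exp}}\label{sec:exp}

We apply Section \ref{sec:def} with $p=p^*+h$, and we put $s=\rho^2/2$. By \eqref{eq:p},
\[
\rho=O(N^{-1/5}),\qquad s=O(N^{-2/5}),\qquad\|P\|^2=O(N^{-1/2}).
\]

\subsection{Upper bound}

Fix a small $\epsilon>0$ and let $\eta=N^{-1/2+\epsilon}$. Our approximate saddle point is
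\begin{equation}\label{eq:D}
D=(2-\theta)I+\Delta,\qquad\theta=\delta-s-\eta=O(N^{-2/5}).
\end{equation}
Let $S=D-U\diag(\lambda+h)U^\top$. With $B=(2-\delta-\Lambda)_+$, we have $U^\top SU=B+s+\eta+E$.

\begin{lemma}\label{lem:pos}
With high probability, $S\succeq\eta/2$ and $\|S\|\le C$.
\end{lemma}

\begin{proof}
The norm bound is clear. Let $x=y+w$, where $y$ is supported on $[1,L]$ and $w$ on $(L,N]$. Since $\delta=o(\kappa_K)$, we have $y^\top By\ge c\|y\|_\kappa^2$. So \eqref{eq:form} gives
\[
y^\top(B+E)y\ge-\Op(\rho\kappa_K^{3/4}+\rho^2\kappa_L^{1/2})|y|^2=-\Op(N^{-1/2})|y|^2.
\]
By \eqref{eq:GDG} and $\delta/\kappa_L=O(N^{-1/5})$,
\[
w^\top(B+E)w\ge(1-\Op(N^{-1/10}))\,w^\top(2-\Lambda)w.
\]
The cross term is $2w^\top U^\top\Delta Uy$. Completing the square in $w$ and using \eqref{eq:second},
\begin{align*}
w^\top(B+E)w+2w^\top U^\top\Delta Uy&\ge-(1+\Op(N^{-1/10}))\,y^\top U^\top\Delta G_L\Delta Uy\\
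&\ge-(s+\Op(N^{-1/2}))|y|^2.
\end{align*}
These bounds hold simultaneously for all $x$. Thus $B+s+E\succeq-\Op(N^{-1/2})$.
\end{proof}

We next bound $\log\det S$ from below. Let $n=\lceil\sqrt N\rceil$ and $H_k=G_k^{1/2}(\Delta-\theta)G_k^{1/2}$. By \eqref{eq:GDG}, $\|H_k\|\prec N^{-1/5}\kappa_k^{-1/2}$ for $k\ge n$. In particular $\|H_n\|\prec N^{-1/30}$.

The matrix $H_n-H_k$ has rank at most $2k$, so the $(2k+1)$-st singular value of $H_n$ is at most $\|H_k\|$. Hence
\[
\tr|H_n|^3\prec n+\sum_{k=n}^NN^{-3/5}\frac Nk\prec N^{1/2}.
\]
By \eqref{eq:Gk}, \eqref{eq:traces} and $|\theta|\|G_n\|_F=O(N^{1/5})$,
\[
\tr H_n=-\theta N+\Op(N^{1/2}),\qquad\tr H_n^2=Ns+\Op(N^{1/2}).
\]
The compression of $S$ to the range of $\Pi_n$ is $G_n^{-1/2}(I+H_n)G_n^{-1/2}$. Its Schur complement in $S$ has size $n$, and is at least $\eta/2$ by Lemma \ref{lem:pos}. Using \eqref{eq:Gk} and $\log(1+x)\ge x-\frac12x^2-|x|^3$ for $|x|\le\frac12$, we obtain
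\[
\log\det S\ge\tfrac12N-\theta N-\tfrac12Ns-\Op(N^{1/2}).
\]
Since $\tr D=N(2-\theta)$ and $q+T/2=t$,
\begin{equation}\label{eq:RD}
R(D)\le Nf_T-qN\theta+\tfrac12TNs+\Op(N^{1/2})=Nf_T-qN\delta+tNs+\Op(N^{1/2+\epsilon}).
\end{equation}
As $F\le R(D)$ and $\epsilon$ is arbitrary, the upper bound follows.

\subsection{Lower bound}

Now let $h=0$ and $A=2-W$. Define $t'$ by $t'\tr P=1-TN^{-1}\tr G_K$. By \eqref{eq:Gk} and \eqref{eq:p}, $t'=t+\Op(N^{-1/5})$. Our trial matrix is $X'=V'V'^\top+X''$, where
\[
V=\sqrt{t'N}\,UP^{1/2},\qquad V'=V-G_L\Delta V,\qquad X''=(I-\Pi_K)+T(G_K-G_L\Delta G_L).
\]
The matrix $H=G_L^{1/2}\Delta G_L^{1/2}$ has norm $\Op(N^{-1/10})$, so $X''\succeq0$ with high probability. We estimate the three quantities in Lemma \ref{lem:dual}(1) with $D=2I$. A single subscript on a matrix denotes a row.

\medskip\noindent{\bf Estimate of $d$.} We have
\[
|V_i|^2=t'(\tr P+2\Delta_{ii})=q+\Op(N^{-1/5}),\qquad\|V\|=O(N^{3/10}).
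\]
Decompose
\[
G_L\Delta V=g_L\Delta V-g_LY+Y',\qquad Y=(I-\Pi_L)\Delta V,\qquad Y'=(G_L-g_L\Pi_L)\Delta V.
\]
By \eqref{eq:top}, $\|(I-\Pi_L)\Delta(I-\Pi_L)\|\prec N^{-7/20}$. Also $|(I-\Pi_L)e_i|\prec N^{-3/20}$. Hence $\|Y\|_F\prec N^{3/20}$ and $|Y_i|\prec N^{-1/5}$.

Apply \eqref{eq:iso} with $x=e_i$, first to each column of $\Delta V$ and then to $\Delta VV^\top e_i$. This gives
\[
|Y'_i|^2\prec N^{-9/10}\rho^2\|V\|_F^2\prec N^{-3/10},\qquad Y'_i\cdot V_i\prec N^{-9/20}\rho\|V\|\prec N^{-7/20}.
\]
Since $2t-2q=T$, it follows that
\[
|V'_i|^2=t'\tr P+T\Delta_{ii}+2g_LY_i\cdot V_i+\Op(N^{-3/10}).
\]
On the other hand, \eqref{eq:HW} and \eqref{eq:resp} give
\[
X''_{ii}=TN^{-1}\tr G_K-T\Delta_{ii}+\Op(N^{-3/10}).
\]
The terms in $\Delta_{ii}$ cancel, and the constants add up to $1$. Thus $\max_i|d_i|\prec N^{-1/5}$ and $|d|\prec N^{1/5}$.

\medskip\noindent{\bf Estimate of $d'$.} The matrix $AV'=AV-\Pi_L\Delta V$ has Frobenius norm $\Op(N^{3/10})$, and the rows of $V'$ have norm $\Op(1)$. By \eqref{eq:iso}, the diagonal entries of
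\[
AX''=A(I-\Pi_K)+T\Pi_K-T\Pi_L\Delta G_L
\]
are $T+\Op(N^{-1/5})$. Hence $|d'|\prec N^{3/10}$, and Lemma \ref{lem:dual}(1) gives $F_N\ge J_{2I}(X')-\Op(N^{1/2})$.

\medskip\noindent{\bf Estimate of $J_{2I}(X')$.} The ranges of $AV$ and $G_L$ are orthogonal. So, by \eqref{eq:second},
\begin{align*}
\langle A,V'V'^\top\rangle&=t'N\sum_ap_a(\delta-p_a)+\tr V^\top\Delta G_L\Delta V\\
&\le qN\delta-2tNs+qNs+\Op(N^{1/2}).
\end{align*}
Next, $\langle A,X''\rangle=TN-T\tr H+O(K)$. For $T>0$, \eqref{eq:Gk} and \eqref{eq:traces} give
\begin{align*}
\log\det X'\ge\log\det X''&=N\log T-\tfrac12N+\log\det(I-H)+O(K\log N)\\
&=N\log T-\tfrac12N-\tr H-\tfrac12Ns+\Op(N^{1/2}).
\end{align*}
The terms in $\tr H$ cancel, and $2t-q-T/2=t$. Therefore
\[
J_{2I}(X')\ge Nf_T-qN\delta+tNs-\Op(N^{1/2}),
\]
which completes the proof of Theorem \ref{thm:exp}.\qed

\section{Poincar\'e inequality at the edge: proof of Theorem \ref{thm:poi}}\label{sec:poi}

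We exploit the extra convexity of the logarithmic interaction near the edge, in the spirit of the Sobolev inequality of Bourgade, Erd\H os and Yau \cite{BEY}. On the convex set $\{\lambda_1>\dots>\lambda_N\}$, the density of $\lambda$ is proportional to $e^{-\mathcal H}$, where $\mathcal H=\frac N4|\lambda|^2-\sum_{a<b}\log(\lambda_a-\lambda_b)$. Its Hessian form is
\[
\mathcal Q(v)=\frac N2|v|^2+\sum_{a<b}\frac{(v_a-v_b)^2}{(\lambda_a-\lambda_b)^2}.
\]
The Brascamp--Lieb inequality \cite{BrL} states that $\Var\Phi\le\E\sup_v(v\cdot\nabla\Phi)^2/\mathcal Q(v)$. Non-rigid $\lambda$ contribute negligibly, because $\mathcal Q(v)\ge\frac N2|v|^2$. By Cauchy--Schwarz on each block, it suffices to show that, for rigid $\lambda$,
\begin{equation}\label{eq:Hardy}
|v|_{[1,l]}^2\le Cl^{1/3}N^{-4/3}\mathcal Q(v)\qquad(N^{1/5}\le l\le N).
\end{equation}

Let $\bar v_l$ be the average of $v_1,\dots,v_l$. Since $\lambda_1-\lambda_l\le C\kappa_l$,
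\begin{equation}\label{eq:osc}
\sum_{a\le l}(v_a-\bar v_l)^2=\frac1l\sum_{a<b\le l}(v_a-v_b)^2\le Cl^{1/3}N^{-4/3}\mathcal Q(v).
\end{equation}
Using this at $l'=\min(2l,N)$ gives $|\bar v_l-\bar v_{l'}|\le Cl^{-1/3}N^{-2/3}\mathcal Q(v)^{1/2}$. Also $|\bar v_N|\le\sqrt2N^{-1}\mathcal Q(v)^{1/2}$. Summing the geometric series along $l,2l,4l,\dots$, we get
\[
|\bar v_l|\le Cl^{-1/3}N^{-2/3}\mathcal Q(v)^{1/2}.
\]
Together with \eqref{eq:osc}, this proves \eqref{eq:Hardy}.\qed

\section{Low temperature: proof of Theorem \ref{thm:low}}\label{sec:low}

The formula for $\E F_N$ follows from Theorem \ref{thm:exp} and \eqref{eq:p}. For the fluctuation, we compare $F_N$ with the linear statistic
\[
\Psi=\tfrac12tN|p^*|^2=t\alpha_T^2N^{1/5}\sum_ag\Big(\frac{\lambda_a-2}\delta\Big),\qquad g(x)=\tfrac12(1+x)_+^2.
\]
We show that both terms in \eqref{eq:split} are $o(N^{2/5})$.

\subsection{Contribution of the eigenvectors}

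\begin{lemma}\label{lem:apriori}
For rigid $\lambda$, we have $\|X\|_F\prec N^{22/25}$.
\end{lemma}

\begin{proof}
Let $z=2+N^{-1/2}$ and $\Gamma=R(zI)-F_N$. By \eqref{eq:Gk}, $R(zI)\le Nf_T+O(N^{1/2})$. So Theorem \ref{thm:exp} gives $\Gamma\prec N^{3/5}$.

Split the indices at $l=\lceil N^{19/25}\rceil$, so that $\kappa_l\asymp N^{-4/25}$. Write $z-\Lambda=A_1\oplus A_2$, and use the block Cholesky decomposition
\[
U^\top XU=\begin{pmatrix}V_1\\V_2\end{pmatrix}\begin{pmatrix}V_1\\V_2\end{pmatrix}^{\!\top}+(0\oplus X_2),
\]
where $V_1$ is $l\times l$ and $X_2\succeq0$. Put $X_1=V_1V_1^\top$. Since $\det X=\det X_1\det X_2$, identity \eqref{eq:gap} becomes
\[
\Gamma=\mathcal B(A_1^{1/2}X_1A_1^{1/2})+\tr V_2^\top A_2V_2+\mathcal B(A_2^{1/2}X_2A_2^{1/2}).
\]
All three terms are nonnegative. Hence $\|V_2\|_F^2\le C\Gamma/\kappa_l$, and $X_2=A_2^{-1/2}(\sqrt T+M)^2A_2^{-1/2}$ for a symmetric $M$ with $\|M\|_F^2\le\Gamma$. We also have $\|V_1\|_F^2\le N$ and $\tr A_2^{-1}\le CN$. Therefore
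\begin{equation}\label{eq:nuc}
\|U^\top XU-X_1\oplus TA_2^{-1}\|_1\le C\big(\sqrt{N\Gamma/\kappa_l}+\Gamma/\kappa_l\big)\prec N^{22/25}.
\end{equation}

The trace norm dominates the $\ell^1$ norm of the diagonal in any orthonormal basis. The diagonal of $X$ is constant. By \eqref{eq:HW}, the diagonal of $U(0\oplus A_2^{-1})U^\top$ is constant up to $\Op(N^{-2/5})$. Put $Q=X_1/N$, and let $w_i$ be as in Lemma \ref{lem:small}. It follows that the vector $(Nw_i^\top Qw_i)_i$ is within $\ell^1$ distance $\Op(N^{22/25})$ of a constant vector. Its average is $\tr Q$, so
\[
\sum_i|Nw_i^\top Qw_i-\tr Q|\prec N^{22/25}.
\]
Lemma \ref{lem:small} gives $\|Q\|_F\prec N^{-3/25}$. We conclude by \eqref{eq:nuc} and $\|A_2^{-1}\|_F=O(N^{3/5})$.
\end{proof}

Take $D$ from \eqref{eq:D} with $h=0$. By \eqref{eq:RD} and the lower bound in Theorem \ref{thm:exp}, $R(D)-F_N\prec N^{1/2+\epsilon}$. Lemma \ref{lem:dual}(2) then gives $\|D-D^*\|_F^2\prec N^{1/2+\epsilon}$. By Lemmas \ref{lem:U} and \ref{lem:apriori}, for small $\epsilon$,
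\begin{equation}\label{eq:varU}
\E\Var_UF_N\le CN^{-1+2\epsilon}\big(N^{-2/5+44/25}+N^{22/25+1/2}\big)\le CN^{19/50+2\epsilon}=o(N^{2/5}).
\end{equation}

\subsection{Contribution of the eigenvalues}

Fix a rigid $\lambda$ at which $\bar F$ is differentiable. Let $h$ be supported on $[1,K]$, with $|h|=N^{-1/4}$. Convexity and Theorem \ref{thm:exp}, averaged over $U$, give
\[
\bar x\cdot h\le\bar F(\lambda+h)-\bar F(\lambda)\le tN\,p^*\cdot h+CN^{1/2+\epsilon}.
\]
The bound is uniform in $h$, and $\nabla\Psi=tNp^*$. Optimizing over $h$ yields
\[
|\nabla(\bar F-\Psi)|_{[1,K]}\le CN^{3/4+\epsilon}.
\]
On the remaining dyadic blocks starting at $K$, the vector $p^*$ vanishes, and \eqref{eq:mono} gives $|\bar x|_{I_j}\le CNk_j^{-1/2}$. By Theorem \ref{thm:poi},
\[
\Var(\bar F-\Psi)^{1/2}\le CN^{-2/3}K^{1/6}N^{3/4+\epsilon}+C(N/K)^{1/3}=O\big(N^{1/5}(\log N)^{-1/3}\big).
\]
Together with \eqref{eq:split} and \eqref{eq:varU}, this proves
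\begin{equation}\label{eq:red}
\Var(F_N-\Psi)=o(N^{2/5}).
\end{equation}

\subsection{The limiting distribution}

Let $\phi$ be $g$, a function in $C_c^2$ vanishing on $(-\infty,-2]$, or the difference of two such functions. Let $Y_\phi$ be $\sum_a\phi((\lambda_a-2)/\delta)$ minus its mean. For rigid $\lambda$, the gradient of $Y_\phi$ is supported on $[1,k]$ with $k=O(N^{2/5})$, and its entries are at most $\delta^{-1}\sup_{x\le1}|\phi'(x)|$. Theorem \ref{thm:poi}, applied to $Y_\phi$ and then to $Y_\phi^2$, gives
\[
\E Y_\phi^2\le C\sup_{x\le1}|\phi'(x)|^2+o(1),\qquad\E Y_\phi^4=O(1).
\]

Choose $g_n\in C_c^2(\R)$ vanishing on $(-\infty,-2]$, with $g_n'\to g'$ uniformly on $(-\infty,1]$. Then $g_n(-x^2)\to g(-x^2)$ in $H^1(\R)$, so $\mathcal V(g_n)\to\mathcal V(g)$. Lemma \ref{lem:LSX} and the two moment bounds show that $Y_g\Rightarrow\mathcal N(0,\mathcal V(g))$ and $\E Y_g^2\to\mathcal V(g)$.

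For $\xi>0$, the Fourier transform of $\frac12(1-x^2)_+^2$ is $\sqrt\pi(2/\xi)^{5/2}J_{5/2}(\xi)$, where $J_{5/2}$ is the Bessel function. The Weber--Schafheitlin formula gives $\int_0^\infty\xi^{-4}J_{5/2}(\xi)^2d\xi=1/(36\pi)$. Hence
\[
\mathcal V(g)=\frac1{4\pi^2}\cdot\frac{64\pi}{36\pi}=\frac4{9\pi^2}.
\]
Since $t\alpha_T^2\cdot\frac2{3\pi}=\sigma_T$, Theorem \ref{thm:low} follows from \eqref{eq:red}.\qed

\section{Critical and high temperature: proofs of Theorems \ref{thm:crit} and \ref{thm:high}}\label{sec:high}

In both proofs we compare with a scalar saddle point $z$. For rigid $\lambda$, put $G=(z-W)^{-1}$ and $\Gamma=R(zI)-F_N\ge0$.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Let $z=2+N^{-1/2}$ and $k=\lceil N^{1/4}\rceil$. Then $1-\mm(z)\sim N^{-1/4}$, so the variance in Lemma \ref{lem:logdet} is $v\sim\frac12\log N$. It suffices to prove that
\begin{equation}\label{eq:critgoal}
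\Var(F_N+\ell_z)=O(1).
\end{equation}
Fix a rigid $\lambda$. We have $z-\lambda_a\asymp\kappa_{\max(a,k)}$, and hence $\|G\|\le C\sqrt N$ and $\|G\|_F\le CN^{5/8}$.

\medskip\noindent{\bf Step 1: the duality gap.} By \eqref{eq:TV}, $b:=(N-\tr G)/k\asymp\sqrt N$. Let $X'=G+b(I-\Pi_k)$. Then $\tr X'=N$, $\|X'\|_F\le CN^{5/8}$ and
\[
J_{zI}(X')\ge J_{zI}(G)-Ck=R(zI)-Ck.
\]
In the notation of Lemma \ref{lem:dual}(1), $|d'|^2\le\|b(z-W)(I-\Pi_k)\|_F^2\le Ck$. By \eqref{eq:HW}, $d_i\prec N^{-3/8}$ and $\E_U|d|^4\le Ck^2$. Hence
\begin{equation}\label{eq:Gamma}
\E_U\Gamma^2\le Ck^2.
\end{equation}

\medskip\noindent{\bf Step 2: the eigenvectors.} By \eqref{eq:gap}, $\|X\|\le\|G\|(1+\sqrt\Gamma)^2$. Lemmas \ref{lem:dual}(2) and \ref{lem:U}, with $D=zI$, give
\[
\Var_UF_N\le CN^{-1/2}\,\E_U[\Gamma(1+\Gamma)]\le C.
\]

\medskip\noindent{\bf Step 3: the indices $a>k$.} Put $\mu_a=(z-\lambda_a)\bar x_a$, so that $\partial_a(\bar F+\ell_z)=(\mu_a-1)/(z-\lambda_a)$. Hadamard's inequality in \eqref{eq:gap}, followed by Jensen's inequality, gives
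\[
\sum_a(\sqrt{\mu_a}-1)^2\le\sum_a(\mu_a-1-\log\mu_a)\le\E_U\Gamma\le Ck.
\]
So for each $a>k$ there is an $a'\in[a/2,a]$ with $\mu_{a'}\le C$. By \eqref{eq:mono}, $\mu_a\le C$ as well. Thus $\sum_{a>k}(\mu_a-1)^2\le Ck$. For the dyadic blocks starting at $k$, we get
\begin{equation}\label{eq:blocks}
N^{-2/3}k_j^{1/6}|\nabla(\bar F+\ell_z)|_{I_j}\le C\sqrt{k/k_j}\qquad(j\ge1).
\end{equation}

\medskip\noindent{\bf Step 4: the indices $a\le k$.} Let $p$ be supported on $[1,k]$, with $\rho=|p|=N^{-3/8}$. Define $\Delta$ and $E$ by \eqref{eq:Delta}, and put $H=G^{1/2}UEU^\top G^{1/2}$. By \eqref{eq:form}, $\|H\|\prec N^{-1/8}$. Since
\[
zI+\Delta-(W+UPU^\top)=G^{-1/2}(I+H)G^{-1/2},
\]
we may use $zI+\Delta$ in \eqref{eq:gap} for the matrix $W+UPU^\top$. With high probability, this gives
\begin{equation}\label{eq:pert}
F(W+UPU^\top)\le R(zI)-\tr H+\tr H^2,
\end{equation}
where $R(zI)$ still refers to $W$. Now
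\[
\tr H=\sum_i\Delta_{ii}(G_{ii}-N^{-1}\tr G)-\tr GUPU^\top,
\]
so \eqref{eq:HW} gives $\E_U|\tr H|\le C\rho\|G\|_F\le Ck$. To bound $\tr H^2$, split $U^\top HU$ into blocks at the index $K$, and use $G\Pi_K\preceq G_K$:
\[
\tr H^2\le\|G\|_F^2\|E_{[K]}\|^2+2\sum_{a\le K}\frac{u_a^\top\Delta G_K\Delta u_a}{z-\lambda_a}+\tr(G_K\Delta)^2.
\]
The first term is $\Op(N^{-1/10})$ by \eqref{eq:top}. The second is $\Op(\rho^2N^{4/5})=\Op(N^{1/20})$ by \eqref{eq:iso}. The third is at most $N\rho^2\le k$ with high probability, by \eqref{eq:traces}.

Averaging \eqref{eq:pert} over $U$ and using \eqref{eq:Gamma}, we get
\[
\bar x\cdot p\le\bar F(\lambda+p)-\bar F(\lambda)\le Ck.
\]
Hence $|\bar x|_{[1,k]}\le CN^{5/8}$. Since also $|\nabla\ell_z|=\|G\|_F\le CN^{5/8}$, the bound \eqref{eq:blocks} holds for $j=0$ too.

Theorem \ref{thm:poi} now gives $\Var(\bar F+\ell_z)=O(1)$. With Step 2 and \eqref{eq:split}, this proves \eqref{eq:critgoal}.
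\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
Let $z=T+1/T$, so that $\mm(z)=1/T$. Apply Lemma \ref{lem:dual}(1) with $D=zI$ and $X'=TG$. Here $J_D(X')=R(D)$ and $d'=0$. By \eqref{eq:TV} and \eqref{eq:HW}, $d_i\prec N^{-1/2}$. Thus $\Gamma\prec1$, and \eqref{eq:gap} gives $\|X-TG\|_F\prec1$.

For rigid $\lambda$, the matrix $X-TG$ is the gradient of $F_N+T\ell_z$ with respect to $W$. The Gaussian Poincar\'e inequality therefore gives $\Var(F_N+T\ell_z)=O(N^{-1+\epsilon})$. We conclude by Lemma \ref{lem:logdet}.
\end{proof}

\appendix
\section{Proofs of auxiliary lemmas}

\begin{proof}[Proof of Lemma \ref{lem:m}]
Regard $\sigma$ as an $N\times m$ matrix. For a standard Gaussian vector $\zeta\in\R^m$, let $c_m=(\E|\zeta|)^2/m$. Since $\Var|\zeta|\le1$, we have $0\le1-c_m\le1/m$.

For the lower bound we use Gaussian rounding, as in \cite{BOV,MS}. Let $Y$ have $m$ independent $\mathcal N(0,X)$ columns, and put $\sigma_i=\sqrt m\,Y_i/|Y_i|$. Then $\E[(\sigma-\sqrt{c_m}Y)Y^\top]=0$. So $m^{-1}\E\sigma\sigma^\top-c_mX$ is positive semidefinite with trace $(1-c_m)N$. Hence
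\[
m^{-1}\E\langle W,\sigma\sigma^\top\rangle\ge\langle W,X\rangle-2N\|W\|/m.
\]
This suffices for $T=0$. For $T>0$, the relative entropy of the law of $\sigma$ with respect to $\omega$ is at most that of the law of $Y$ with respect to the standard Gaussian, which is $-\frac m2\log\det X$. The Gibbs variational principle gives $F_{N,m}\ge F_N-2N\|W\|/m$.

The upper bound is immediate for $T=0$. For $T>0$, let $M=(D^*-W)/T$, and now let $Y$ be a standard Gaussian $N\times m$ matrix. Then
\[
\E\exp\big(-\tfrac12\langle M-I,YY^\top\rangle\big)=(\det M)^{-m/2}.
\]
The normalized rows $\sigma$ have law $\omega$, and $\E[YY^\top\mid\sigma]=\sigma\sigma^\top+(1-c_m)(mI-\sigma\sigma^\top)$. The matrix $mI-\sigma\sigma^\top$ has zero diagonal and trace norm at most $2mN$. Jensen's inequality, conditionally on $\sigma$, gives
\[
\int\exp\big(-\tfrac12\langle M-I,\sigma\sigma^\top\rangle\big)d\omega\le(\det M)^{-m/2}e^{N\|W\|/T}.
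\]
Finally, $\langle W,\sigma\sigma^\top\rangle=m\tr D^*-mNT-T\langle M-I,\sigma\sigma^\top\rangle$. Thus $F_{N,m}\le R(D^*)+2N\|W\|/m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:logdet}]
For $z\le w\le N$, put $\psi(x)=\chi(x)/(w-x)$ and $\mm_N(w)=N^{-1}\sum_a\psi(\lambda_a)$. Define
\[
b=\int_z^N\frac{\mm'(w)}{\sqrt{w^2-4}}\,dw=O(\log N),\qquad Y=\ell_z-N\int\log(z-x)\rho_{sc}(x)dx-b.
\]
By \eqref{eq:TV}, $Y\prec1$ and
\begin{equation}\label{eq:Y}
Y+b=-\int_z^NN(\mm_N-\mm)(w)\,dw+\Op(N^{-1}).
\end{equation}
Fix an integer $j\ge0$, and use the identity $\sum_a\int\partial_a(\psi(\lambda_a)Y^je^{-\mathcal H})\,d\lambda=0$. Up to a negligible error from non-rigid $\lambda$, it reads
\[
\E\Big[Y^j\big(N(\mm_N^2-w\mm_N+1)-\mm_N'\big)-\frac{2j}NY^{j-1}\sum_a\frac{\chi(\lambda_a)}{(w-\lambda_a)(z-\lambda_a)}\Big]=0.
\]
We have
\[
\mm_N^2-w\mm_N+1=-\sqrt{w^2-4}\,(\mm_N-\mm)+(\mm_N-\mm)^2,\qquad
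\int\frac{\rho_{sc}(x)\,dx}{(w-x)(z-x)}=\frac{\mm(z)\mm(w)}{1-\mm(z)\mm(w)}.
\]
Estimating the errors by \eqref{eq:TV}, we find
\[
-\sqrt{w^2-4}\;\E[Y^jN(\mm_N-\mm)]=\mm'(w)\E Y^j+\frac{2j\,\mm(z)\mm(w)}{1-\mm(z)\mm(w)}\E Y^{j-1}+O\Big(\frac{N^{\epsilon-1}}{(w-2)(z-2)}\Big).
\]
Divide by $\sqrt{w^2-4}$ and integrate over $[z,N]$, using $dw/\sqrt{w^2-4}=-d\mm/\mm$. By \eqref{eq:Y},
\[
\E Y^{j+1}=jv\,\E Y^{j-1}+O(N^{-1/4+\epsilon}).
\]
This is the Gaussian moment recursion. Since $v$ is bounded below, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:small}]
Use $z_i$ and $\Sigma$ from the proof of Lemma \ref{lem:top}. Then $Nw_i^\top Qw_i=z_i^\top Q'z_i$ with $Q'=\Sigma^{-1/2}Q\Sigma^{-1/2}$, and $\|Q'-Q\|_1\prec\sqrt{l/N}$. Define
\[
\Xi=\sup_{\|M\|_1\le1}\Big|\frac1N\sum_i|\langle z_iz_i^\top-I,M\rangle|-\E|\langle z_1z_1^\top-I,M\rangle|\Big|,
\]
where $M$ ranges over symmetric matrices. Symmetrization, the contraction principle and desymmetrization \cite{LT} give, for each $r\ge1$,
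\[
(\E\,\Xi^r)^{1/r}\le8(\E\|\Sigma-I\|^r)^{1/r}\le C_r\sqrt{l/N}.
\]
Hence $\Xi\prec\sqrt{l/N}$. The $L^1$ and $L^2$ norms of a Gaussian quadratic polynomial are comparable, so $\E|\langle z_1z_1^\top-I,M\rangle|\ge c\|M\|_F$ for every deterministic symmetric $M$. Therefore
\[
c\|Q'\|_F\le\frac1N\sum_i|z_i^\top Q'z_i-\tr Q'|+\Xi\,\|Q'\|_1.
\]
Replacing $\|Q'\|_F$ and $\tr Q'$ by $\|Q\|_F$ and $\tr Q$ costs $\Op(\sqrt{l/N})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJKT} J. R. L. de Almeida, R. C. Jones, J. M. Kosterlitz and D. J. Thouless, The infinite-ranged spin glass with $m$-component spins, {\it J. Phys. C} {\bf 11}, 1978.

\bibitem{AL} P. M. Aronow and P. Lopatto, Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model, arXiv:2609.09103, 2026.

\bibitem{AB} T. Aspelmeier and A. Braun, Sample-to-sample fluctuations and bond chaos in the $m$-component spin glass, {\it Phys. Rev. B} {\bf 81}, 2010; arXiv:1001.0893.

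\bibitem{AM} T. Aspelmeier and M. A. Moore, Generalized Bose--Einstein phase transition in large-$m$ component spin glasses, {\it Phys. Rev. Lett.} {\bf 92}, 2004.

\bibitem{BL} J. Baik and J. O. Lee, Fluctuations of the free energy of the spherical Sherrington--Kirkpatrick model, {\it J. Stat. Phys.} {\bf 165}, 2016.

\bibitem{BEY} P. Bourgade, L. Erd\H os and H.-T. Yau, Edge universality of beta ensembles, {\it Comm. Math. Phys.} {\bf 332}, 2014.

\bibitem{BrL} H. J. Brascamp and E. H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, {\it J. Funct. Anal.} {\bf 22}, 1976.

\bibitem{BOV} J. Bri\"et, F. M. de Oliveira Filho and F. Vallentin, The positive semidefinite Grothendieck problem with rank constraint, {\it Proc. ICALP}, 2010.

\bibitem{CLSX} Y. Cheng, S.-H. Liu, Q.-M. Shao and J.-Y. Xu, Critical-window fluctuations and disorder universality for the Sherrington--Kirkpatrick model, arXiv:2609.07446, 2026.

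\bibitem{DH} H. Du and B. Huang, Fluctuations of the Sherrington--Kirkpatrick free energy at critical temperature, arXiv:2607.02172, 2026.

\bibitem{EYY} L. Erd\H os, H.-T. Yau and J. Yin, Rigidity of eigenvalues of generalized Wigner matrices, {\it Adv. Math.} {\bf 229}, 2012.

\bibitem{GW} M. X. Goemans and D. P. Williamson, Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming, {\it J. ACM} {\bf 42}, 1995.

\bibitem{Hastings} M. B. Hastings, Ground state and spin glass phase of the large $N$ infinite range spin glass via supersymmetry, {\it J. Stat. Phys.} {\bf 99}, 2000.

\bibitem{Joh} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, {\it Duke Math. J.} {\bf 91}, 1998.

\bibitem{JKOP} I. M. Johnstone, Y. Klochkov, A. Onatski and D. Pavlyshyn, Spin glass to paramagnetic transition and triple point in spherical SK model, {\it J. Stat. Phys.} {\bf 191}, 2024.

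\bibitem{KRT} R. Kueng, H. Rauhut and U. Terstiege, Low rank matrix recovery from rank one measurements, {\it Appl. Comput. Harmon. Anal.} {\bf 42}, 2017.

\bibitem{Landon} B. Landon, Free energy fluctuations of the two-spin spherical SK model at critical temperature, {\it J. Math. Phys.} {\bf 63}, 2022.

\bibitem{LT} M. Ledoux and M. Talagrand, {\it Probability in Banach Spaces}, Springer, 1991.

\bibitem{LL} J. O. Lee and Y. Li, Spherical Sherrington--Kirkpatrick model for deformed Wigner matrix with fast decaying edges, arXiv preprint, 2021.

\bibitem{LDY} L. W. Lee, A. Dhar and A. P. Young, Spin glasses in the limit of an infinite number of spin components, {\it Phys. Rev. E} {\bf 71}, 2005.

\bibitem{LSX} Y. Li, K. Schnelli and Y. Xu, Central limit theorem for mesoscopic eigenvalue statistics of deformed Wigner matrices and sample covariance matrices, {\it Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 57}, 2021; arXiv:1909.12821.

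\bibitem{Meckes} E. Meckes, {\it The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press, 2019.

\bibitem{MS} A. Montanari and S. Sen, Semidefinite programs on sparse random graphs and their application to community detection, {\it Proc. STOC}, 2016.

\bibitem{OAI} OpenAI, The low-temperature Sherrington--Kirkpatrick fluctuation scale, and The low-temperature Sherrington--Kirkpatrick free-energy limiting law, preprints, github.com/openai/math, 2026.

\bibitem{Tropp} J. A. Tropp, User-friendly tail bounds for sums of random matrices, {\it Found. Comput. Math.} {\bf 12}, 2012.

\end{thebibliography}
\end{document}
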